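\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{construction}[theorem]{Construction}

\DeclareMathOperator{\Vect}{Vect}
\DeclareMathOperator{\Higgs}{Higgs}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ev}{ev}
\newcommand{\eh}{\mathrm{\acute{e}h}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}
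\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Gh}{\widehat{\mathbb{G}}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\begin{document}

\title{A $p$-adic Simpson correspondence for degenerating families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $v$-vector bundles on a proper algebraic family over a perfectoid base are equivalent to relative Higgs bundles, locally in the $v$-topology of the base. The family need not be flat, and its fibres may have arbitrary singularities. The same holds for constant analytic families, and for analytic families over a smooth curve that are defined over a $p$-adic field. Over a point this is the theorem of Cai and Liu. As a consequence we obtain homeomorphisms of relative moduli spaces that extend across the singular fibres.
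\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a complete algebraically closed extension $C$ of $\QQ_p$. The $p$-adic Simpson correspondence describes the pro-\'etale vector bundles on a proper rigid-analytic variety $X$ over $C$ in terms of Higgs bundles. It is due to Faltings \cite{Fal} for smooth curves and to Heuer \cite{Heu25} for smooth $X$ of any dimension. Cai and Liu \cite[Theorem 1.1]{CL} removed the smoothness assumption and obtained an equivalence $\Vect(X_\proet)\simeq\Higgs(X_\eh)$. These theorems treat one variety at a time. Since singular varieties often arise as limits of smooth ones, one may ask whether the correspondences on the fibres of a degeneration fit together. The purpose of this article is to construct a correspondence on the whole family.

A \emph{product of points} is a perfectoid space $\Spa(R,R^+)$ with $R^+=\prod_{i\in I}C_i^+$ and $R=R^+[1/p]$, where the $(C_i,C_i^+)$ are complete algebraically closed affinoid fields over $(C,\cO_C)$. Such spaces form a basis of the $v$-topology. We write $K$ for a complete discretely valued subfield of $C$ with perfect residue field.

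\begin{theorem}[Theorem \ref{thm.main}]\label{intro.main}
Let $T=\Spa(R,R^+)$ be a product of points, and let $\cX\to T$ be one of the following:
\begin{enumerate}
\item the analytification of any proper $R$-scheme of finite presentation;
\item a base change of any proper morphism $X\to S$ of rigid-analytic varieties over $K$, where $S$ is a smooth curve;
\item the product $X\times T$, for any proper rigid-analytic variety $X$ over $C$.
\end{enumerate}
Then there is an exact $R$-linear equivalence of symmetric monoidal categories
\[
\Vect(\cX_v)\simeq\Higgs(\cX/T).
\]
\end{theorem}

By (1), every projective morphism of rigid-analytic varieties over $C$ has a Simpson correspondence $v$-locally on its base. There is no condition on the singularities, no flatness assumption, and no smallness condition on the bundles. The right-hand side is defined by testing against smooth families.

\begin{definition}
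A Higgs bundle on $\cX/T$ assigns to each perfectoid $T'\to T$, each smooth $Y\to T'$ and each $T$-morphism $Y\to\cX$ a Higgs bundle on $Y$ relative to $T'$, compatibly with pullback.
\end{definition}

If $\cX\to T$ is smooth, this is the usual notion. If $T=\Spa(C)$, it is the category $\Higgs(X_\eh)$ (Corollary \ref{cor.eh}), so case (3) with $T=\Spa(C)$ gives an equivalence as in \cite{CL}. For a semistable family, the Higgs fields are the logarithmic ones with vanishing residues (Example \ref{ex.residue}).

\begin{remark}
The closest earlier results in families are the following. Heuer and Xu \cite{HX} treat $X\times T$ for a fixed smooth projective curve $X$. They show that the two moduli spaces are in general nontrivial twists of each other, so some localization on the base is to be expected. Ansch\"utz, Heuer and Le Bras \cite{AHLB} treat small objects on families with good reduction. The Simpson gerbe of Bhatt and Zhang gives a twisted equivalence on any smooth rigid space over $C$; see \cite[Theorem 4.2.2]{Bha}. We know of no earlier correspondence without a smallness condition for a family over a perfectoid base whose fibres degenerate.
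\end{remark}

The construction also works over profinite sets, and this gives a continuity statement. For a proper morphism $X\to S$, let $M_v(X/S)$ be the set of pairs consisting of a point $s\in S(C)$ and an isomorphism class in $\Vect(X_{s,\proet})$. Define $M_{\Higgs}(X/S)$ in the same way from $\Higgs(X_{s,\eh})$. As in \cite{HX}, both sets are topologized by families over profinite sets.

\begin{theorem}[Theorem \ref{thm.homeo}]\label{intro.homeo}
Let $X\to S$ be a proper morphism over $K$, where $S$ is a smooth affinoid curve. Then the correspondences on the fibres can be chosen so that they define a homeomorphism
\[
M_v(X/S)\simeq M_{\Higgs}(X/S)
\]
over $S(C)$. For a proper morphism of $C$-schemes of finite type with affine base of any dimension, the same holds after an $h$-covering of the base.
\end{theorem}

The argument of \cite{CL} descends from a smooth proper hypercover. This is not available in families: a multiplicative degeneration of elliptic curves has monodromy of infinite order, so no finite base change of it is dominated by a smooth proper family. We use hypercovers by families with monomial singularities instead, which we obtain from the semistable reduction theorem of Adiprasito, Liu and Temkin \cite{ALT}. On such a family, the lifts to $B_{\mathrm{dR}}^+/\xi^2$ whose coordinates are unit multiples of Teichm\"uller elements form a torsor. Its structure group is a sheaf of tangent vectors which is not locally free, but on which every Higgs field can be evaluated. We use this torsor twice: first to prove descent for Higgs fields, and then to twist Higgs bundles into $v$-bundles.

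Several ingredients are borrowed. The torsor is a variant of the Higgs--Tate torsor of \cite{AGT}. Twisting along the spectral cover is the method of \cite{Heu25}. Exponentiating a torsor through the primitive comparison theorem, over a strictly totally disconnected base, is an idea of \cite[\S1.4]{HX}.

\begin{remark}
One would like Theorem \ref{intro.main} for every proper morphism of rigid-analytic varieties over $C$. We do not prove this. Theorem \ref{thm.framed} reduces it to the existence of a framed hypercover. For families over $K$, what our construction lacks is an analytic semistable reduction theorem over bases of dimension at least two; compare the introduction of \cite{ATW}. We do not know whether the $h$-covering in Theorem \ref{intro.homeo} is necessary, and we do not compare our functor with those of \cite{Heu25,CL}.
\end{remark}

\subsection{Organization of the article}
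Section 2 introduces relative Higgs bundles and frames, and proves descent along framed hypercovers. Section 3 constructs the correspondence for any family with a framed hypercover. Section 4 produces such hypercovers and deduces the two theorems above.

\begin{convention}
We work with small $v$-sheaves on perfectoid spaces over $C$, with the set-theoretic conventions of \cite{Sch17}. We use the same name for an adic space and its $v$-sheaf. The sheaf $\cO$ is the completed structure sheaf, and a $v$-bundle is a finite locally free $\cO$-module. On a perfectoid space these are the usual vector bundles, and on a rigid-analytic variety they are the pro-\'etale vector bundles \cite[Theorem 3.5.8]{KL}. A geometric point is a map from $\Spa(C',\cO_{C'})$, with $C'$ complete and algebraically closed. We use the following facts without comment.
\begin{enumerate}
\item A section of a $v$-bundle is determined by its values at geometric points, and its zero locus is closed.
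\item Quasi-compact maps that are surjective on points are $v$-covers \cite[Lemma 12.11]{Sch17}. Examples are proper surjections and finite Zariski closed covers.
\item Functions on, and maps between, the $v$-sheaves of rigid-analytic varieties are those of their seminormalizations \cite[Theorem 8.2.3]{KL}, \cite[Proposition 10.2.3]{SW}.
\end{enumerate}
Fix $\epsilon=(1,\zeta_p,\dots)\in C^\flat$ and use it to omit Tate twists. Put $\xi=[\epsilon]-1$ and $\BB=\mathbb{B}^+_{\mathrm{dR}}/\xi^2$. This is a sheaf of $K$-algebras and a square-zero extension of $\cO$ by $\xi\cO$. For a perfectoid space $U$, let $\widetilde U$ be its thickening with structure sheaf $\BB$. Finally put $\Gh=1+\cO^{\circ\circ}$, so that $\log:\Gh\to\cO$ is surjective with kernel $\mu_{p^\infty}$.
\end{convention}

\section{Descent of Higgs bundles in families}

\subsection{Recollection of the geometric Sen operator}
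Let $Y$ be a smooth rigid-analytic variety over $C'$, let $y\in Y(C')$, and let $y_1,\dots,y_e$ be invertible \'etale coordinates near $y$. The compatible systems $y_i^\flat$ of $p$-power roots form the \emph{Kummer torsor} $Y_\infty$ under $\Gamma=\ZZ_p^e$, where $\gamma$ multiplies $y_i^\flat$ by $\epsilon^{\gamma_i}$. Put
\[
\partial_i=y_i\,\partial/\partial y_i,\qquad \partial_\gamma=\textstyle\sum_i\gamma_i\partial_i .
\]
Choose a point of $Y_\infty$ above $y$. For each $m$, it reduces $Y_\infty$ to a $p^m\Gamma$-torsor $Y_\infty^{(m)}$ on a neighbourhood of $y$. For commuting matrices $A_1,\dots,A_e\in M_n(\cO_{Y,y})$ and $m\gg0$, set
\[
V(A)=Y_\infty^{(m)}\times^{p^m\Gamma}\cO^n,\qquad\text{with $\gamma$ acting by }\exp(\textstyle\sum_i\gamma_iA_i).
\]
This is a germ of a $v$-bundle at $y$, and it does not depend on $m$.

\begin{theorem}[{\cite[\S6]{Heu22}, \cite[\S4]{HX}; see also \cite{RC}, \cite[Theorem 4.8]{Heu25}}]\label{thm.sen}
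Let $Y\to T'$ be a smooth morphism to a perfectoid space.
\begin{enumerate}
\item Every $v$-bundle $V$ on $Y$ has a Sen operator $\eta_V\in H^0(Y_v,\End(V)\otimes\Omega^1_{Y/T'})$, with $\eta_V\wedge\eta_V=0$. It is functorial in $V$ and in $Y\to T'$.
\item \'Etale vector bundles on $Y$ embed fully faithfully into $v$-bundles. The essential image consists of those $V$ with $\eta_V=0$.
\item In the situation above, every germ of a $v$-bundle at $y$ is isomorphic to some $V(A)$. The morphisms $V(A)\to V(A')$ are the matrices over $\cO_{Y,y}$ intertwining $A$ and $A'$, and $\eta_{V(A)}=\sum_iA_i\,d\log y_i$.
\end{enumerate}
\end{theorem}

Part (3) is the local Simpson correspondence on germs. It also fixes our sign for $\eta$.

\subsection{Relative Higgs bundles}
Let $T$ be an affinoid perfectoid space.

\begin{definition}
A \emph{proper family} over $T$ is a quasi-compact quasi-separated $v$-sheaf $\cX\to T$ whose geometric fibres are proper rigid-analytic varieties.

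A \emph{test object} consists of a perfectoid $T'\to T$, a smooth $Y\to T'$ and a $T$-morphism $Y\to\cX$. Morphisms of test objects are commutative squares over $\cX\to T$. For a $v$-bundle $V$ on $\cX$, put
\[
\Omega^k(\cX/T,V)=\lim H^0(Y_v,V\otimes\Omega^k_{Y/T'}),\qquad \Higgs(\cX/T)=\lim\Higgs(Y/T'),
\]
with limits over all test objects. Here $\Higgs(Y/T')$ is the category of \'etale vector bundles $E$ with a linear map $\theta:E\to E\otimes\Omega^1_{Y/T'}$ such that $\theta\wedge\theta=0$.
\end{definition}

By Theorem \ref{thm.sen}, every $v$-bundle $V$ on $\cX$ has a Sen operator $\eta_V\in\Omega^1(\cX/T,\End V)$.

\begin{lemma}\label{lem.pairs}
The category $\Higgs(\cX/T)$ is equivalent to the category of pairs $(E,\theta)$, where $E$ is a $v$-bundle on $\cX$ with $\eta_E=0$, and $\theta\in\Omega^1(\cX/T,\End E)$ satisfies $\theta\wedge\theta=0$.
\end{lemma}

\begin{proof}
The values of a Higgs bundle on the test objects with $Y=T'$ form a $v$-bundle $E$. For a general test object, every perfectoid $U\to Y$ gives a morphism from $U/U$ to $Y/T'$. Hence $E|_Y$ is the $v$-bundle attached to the given \'etale bundle on $Y$. The claim now follows from Theorem \ref{thm.sen}(2).
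\end{proof}

A \emph{stratification} of a rigid-analytic variety is a finite partition into smooth Zariski locally closed subvarieties.

\begin{lemma}\label{lem.separated}
Let $W\to\cX$ be a surjection of proper families, and suppose that every geometric fibre of $W$ is stratified. If $\alpha\in\Omega^k(\cX/T,V)$ vanishes on every stratum, then $\alpha=0$.
\end{lemma}

\begin{proof}
Vanishing can be checked on geometric fibres of test objects. So let $Y\to\cX_t$ be a map from a smooth rigid-analytic variety to a geometric fibre. The zero locus of $\alpha|_Y$ is closed. It is therefore enough to show that every nonempty affinoid open of $Y$, which we again call $Y$, contains a nonempty open that lifts to a stratum of $W_t$.

Let $Y'$ be a resolution of $(Y\times_{\cX_t}W_t)_{\mathrm{red}}$ \cite{Tem}. Then $Y'\to Y$ is a proper surjection of smooth spaces in characteristic zero, so it is smooth over a dense open \cite[\S2]{BH}. Thus it has a section over some polydisc in $Y$. The preimages of the strata are finitely many Zariski locally closed subsets covering this polydisc, and one of them contains a nonempty open.
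\end{proof}

\subsection{Frames}
The next definition replaces the tangent bundle and the torsor of lifts of a smooth variety. We write $\Theta_Y$ for the tangent bundle of $Y$, viewed as a $v$-bundle.

\begin{definition}\label{def.frame}
A \emph{frame} on a proper family $W\to T$ consists of an $\cO$-module $\cT$ on $W_v$, a $\cT$-torsor $\cL$, a stratification of each geometric fibre, and an identification $\cT|_Y=\Theta_Y$ for each stratum $Y$. The last two data must be compatible with extension of $C'$. We require:
\begin{enumerate}
\item[(F1)] $\cT$ is a quotient of a $v$-bundle $\cF$ whose restriction to each geometric fibre is an analytic vector bundle.
\item[(F2)] Let $w:U\to W$ be affinoid perfectoid and $\tau\in\cT(U)$. After a $v$-cover of $U$, there are a closed disc $\mathbb{D}$ and a $T$-morphism $\beta:U\times\mathbb{D}\to W$ with $\beta|_{U\times0}=w$ and the following property. For each geometric point $u$ of $U$, the disc $\beta_u$ lies in a stratum and has derivative $\tau(u)$ at $0$.
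\item[(F3)] Near each classical point of a stratum $Y$, there are a Kummer torsor and a map $Y_\infty\to\cL|_Y$ which is equivariant for $\gamma\mapsto\partial_\gamma$.
\end{enumerate}
A morphism of framed families is a $T$-morphism $d:W'\to W$ with a linear map $\delta:\cT'\to d^*\cT$ and an equivariant map $\delta:\cL'\to d^*\cL$. We require that $d$ sends each connected component of a stratum into a stratum, and that $\delta$ is the differential there.
\end{definition}

\begin{example}\label{ex.smooth}
Let $X$ be smooth and proper over $C$, with a flat lift $\mathbb{X}$ to $\BB(C)$. On $X\times T$, take the trivial stratification and $\cT=\Theta_X$. Let $\cL(U)$ be the set of lifts $\widetilde U\to\mathbb{X}$ over $\BB(C)$. This is a frame, functorially in $\mathbb{X}$. Indeed, choose invertible \'etale coordinates $y_i$ locally on $\mathbb{X}$. For (F2) and $\tau=\sum a_i\partial_i$, use the disc with coordinates $y_i(w)\exp(a_iz)$, for $z$ small. For (F3), send $y^\flat$ to the lift with coordinates $[y_i^\flat]$. This map is equivariant because $[\epsilon]^{\gamma_i}=1+\gamma_i\xi$.
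\end{example}

\begin{lemma}\label{lem.ev}
Let $W$ be framed and $\alpha\in\Omega^1(W/T,V)$. There is a unique linear map $\ev(\alpha):\cT\to V$ which restricts to $\alpha|_Y:\Theta_Y\to V|_Y$ on every stratum. Its formation commutes with morphisms of framed families.
\end{lemma}

\begin{proof}
A geometric point of $W$ is a classical point of a stratum, so all values of $\ev(\alpha)(\tau)$ are prescribed. For $\beta$ as in (F2), the section $(\beta^*\alpha)(\partial/\partial z)|_{z=0}$ has these values. It therefore descends along the $v$-cover. Linearity and functoriality can be checked at geometric points.
\end{proof}

\subsection{Descent of Higgs bundles}
By a \emph{hypercover} of $\cX$ we mean an augmented semi-simplicial object $W_\bullet\to\cX$ in degrees $0,1,2$ such that each $W_i$ surjects onto its matching object $M_i$. Here $M_0=\cX$ and $M_1=W_0\times_\cX W_0$, and $M_2\subset W_1^3$ consists of the triples of edges that form a triangle. We include degree $2$ because the cocycle condition lives there.

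Degeneracies are not needed for descent. Indeed, two edges with the same endpoints are locally completed to triangles by the same pair of edges. So a gluing isomorphism on $W_1$ that satisfies the cocycle condition descends to $M_1$.

A hypercover is \emph{framed} if it is a diagram of framed families. Fix a framed hypercover of a proper family $\cX$. For a $v$-bundle $V$ on $\cX$, let $\Hom(\cT_\bullet,V)$ be the set of linear maps $\phi_0:\cT_0\to V|_{W_0}$ whose two pullbacks $\cT_1\to V|_{W_1}$ agree. Such a map induces maps $\phi_i:\cT_i\to V|_{W_i}$ compatible with all faces.

\begin{proposition}\label{prop.forms}
The map $\ev:\Omega^1(\cX/T,V)\to\Hom(\cT_\bullet,V)$ is injective. It is bijective if $\eta_V=0$.
\end{proposition}

\begin{proof}
Injectivity is Lemma \ref{lem.separated}. Suppose that $\eta_V=0$ and let $\phi\in\Hom(\cT_\bullet,V)$. The pushouts $\phi_{i*}\cL_i$ form a descent datum, so they come from a $V$-torsor $\cM$ on $\cX$. Put $V'=\cM\times^V(V\oplus\cO)$, where $v$ acts by $(v',c)\mapsto(v'+cv,c)$. This is an extension of $\cO$ by $V$. Both have Sen operator zero, so $\eta_{V'}$ factors through a form $\alpha\in\Omega^1(\cX/T,V)$.

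Near a classical point of a stratum of $W_0$, the bundle $V$ is trivial. By (F3), the germ of $V'$ is then $V(A)$ with
\[
A_i=\begin{pmatrix}0&\phi_0(\partial_i)\\0&0\end{pmatrix}.
\]
Theorem \ref{thm.sen}(3) gives $\alpha(\partial_i)=\phi_0(\partial_i)$. Since classical points are dense, $\ev(\alpha)=\phi$.
\end{proof}

For a framed family $W$, let $\Mod(\cT)$ be the category of pairs $(V,\theta)$, where $V$ is any $v$-bundle and $\theta:\cT\to\End V$ is a linear map with commuting values. The tensor product carries the field $\theta\otimes1+1\otimes\theta'$. Let $\Mod(\cT_\bullet)$ be the limit of the categories $\Mod(\cT_i)$. By descent for $v$-bundles, its objects are the $v$-bundles $V$ on $\cX$ equipped with some $\theta\in\Hom(\cT_\bullet,\End V)$ with commuting values.

\begin{corollary}\label{cor.embed}
Both $\Higgs(\cX/T)$ and $\Vect(\cX_v)$ are full monoidal subcategories of $\Mod(\cT_\bullet)$. The first is defined by the condition $\ev(\eta_V)=0$, and the second by $\ev(\eta_V)=\theta$.
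\end{corollary}

\begin{proof}
For Higgs bundles, combine Lemma \ref{lem.pairs} with Proposition \ref{prop.forms} for $\End E$. By Lemma \ref{lem.separated}, we have $\theta\wedge\theta=0$ if and only if $\ev(\theta)$ has commuting values. By the same lemma, compatibility of a morphism with Higgs fields can be checked after applying $\ev$.

For $v$-bundles, use $V\mapsto(V,\ev(\eta_V))$. This functor is fully faithful because every morphism commutes with the Sen operators. It is monoidal because $V(A)\otimes V(A')=V(A\otimes1+1\otimes A')$.
\end{proof}

We recall the following result of Guo, which also appears as \cite[Proposition 4.5]{CL}.

\begin{proposition}[{\cite[Proposition 7.4.4]{Guo}}]\label{prop.guo}
Every proper rigid-analytic variety $X$ over $C$ has a $2$-truncated smooth proper $\eh$-hypercover $X_\bullet$ which lifts, as a diagram, flatly to $\BB(C)$.
\end{proposition}

By Example \ref{ex.smooth}, the diagram $X_\bullet\times T$ is then a framed hypercover of $X\times T$.

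\begin{corollary}\label{cor.eh}
For a proper rigid-analytic variety $X$ over $C$, we have $\Higgs(X/\Spa(C))\simeq\Higgs(X_\eh)$.
\end{corollary}

\begin{proof}
By Corollary \ref{cor.embed} and Theorem \ref{thm.sen}(2), the left side is the category of descent data for ordinary Higgs bundles on $X_\bullet$. So is the right side, because $\eh$-Higgs bundles form an $\eh$-stack and agree with ordinary Higgs bundles on smooth varieties \cite[Proposition 2.16]{CL}.
\end{proof}

\section{Framed families and $p$-adic Simpson correspondence}

In this section $T=\Spa(R,R^+)$ is strictly totally disconnected. We construct an autoequivalence of $\Mod(\cT_\bullet)$ that carries one subcategory of Corollary \ref{cor.embed} onto the other.

\subsection{Exponentials of torsors}

\begin{definition}
An \emph{exponential} on $T$ is a homomorphism $\Exp:R\to1+R^{\circ\circ}$ such that:
\begin{enumerate}
\item $\log\circ\Exp$ is the identity;
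\item $\Exp$ is the exponential series on $p^NR^{\circ\circ}$, for some $N\ge2$;
\item $\Exp(er)=e\Exp(r)+1-e$ for all $r\in R$ and all idempotents $e\in R$.
\end{enumerate}
\end{definition}

\begin{example}\label{ex.exp}
Every complete algebraically closed $C'$ has an exponential extending the series on $p^2\cO_{C'}$, because $\mu_{p^\infty}$ is divisible. An exponential on $C$ induces one on $\underline P=\Spa(C^0(P,C),C^0(P,\cO_C))$, naturally in the profinite set $P$.

A product of points is strictly totally disconnected \cite[\S1]{Gle}, and it has an exponential. To see this, choose an exponential as above on each $C_i$ and apply them coordinatewise. If $p^kr\in p^2R^\circ$, then $\Exp(r)^{p^k}\in1+p^2R^\circ$. Hence $(\Exp(r)-1)^{p^k}\in pR^\circ$, and so $\Exp(r)\in1+R^{\circ\circ}$.
\end{example}

Fix an exponential on $T$ for the rest of this section.

\begin{proposition}\label{prop.exp}
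For every proper family $Z\to T$, there is a symmetric monoidal functor $\cM\mapsto\Exp(\cM)$ from $\cO$-torsors to $\Gh$-torsors on $Z_v$, with a monoidal isomorphism $\log_*\Exp(\cM)\simeq\cM$. These data commute with pullback along maps of proper families, and with base changes $T'\to T$ that respect the exponentials.
\end{proposition}

\begin{proof}
The rules $e\mapsto eR$ and $e\mapsto p^NeR^{\circ\circ}$ define sheaves on the profinite set $\pi_0T$. Let $\cR\supset\cR_N$ be their inverse images on $Z_v$. Put $\cO_N=p^N\cO^{\circ\circ}$, and let $\cO^c$ be the pushout of $\cR\leftarrow\cR_N\to\cO_N$. There is a natural map $\iota:\cO^c\to\cO$. The maps $\Exp$ on $\cR$ and $\exp$ on $\cO_N$ define a homomorphism $\cO^c\to\Gh$ whose logarithm is $\iota$.

We claim that $\iota$ induces an isomorphism on $R\Gamma(Z_v,-)$. Granting this, $\iota$ induces an equivalence on torsors. We define $\Exp(\cM)$ by inverting this equivalence and pushing out to $\Gh$. All the stated compatibilities follow, and increasing $N$ does not change the result.

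To prove the claim, we must show that
\begin{equation}\label{eq.prim}
R\Gamma(Z_v,\cR/\cR_N)\to R\Gamma(Z_v,\cO/\cO_N)
\end{equation}
is an isomorphism. Choose a simplicial $v$-hypercover of $Z$, in all degrees, by strictly totally disconnected spaces. Both sheaves are acyclic on such a space $U=\Spa(A,A^+)$. For the first, this holds because it comes from the \'etale site \cite[Propositions 14.7 and 14.8]{Sch17}. Its sections can be computed on $\pi_0U$. For the second, it follows from almost acyclicity of $\cO^+$ \cite[Proposition 8.8]{Sch17}. Its sections are $A/p^NA^{\circ\circ}$.

Thus \eqref{eq.prim} is obtained by taking global sections of a map of complexes of sheaves on $\pi_0T$. Global sections on a profinite set are exact, so we may pass to stalks. By the descriptions just given, the stalk at a component $\Spa(C',C'^+)$ is the same map for the base change of the hypercover to that component. The descriptions do not involve $A^+$, so we may also replace $C'^+$ by $\cO_{C'}$.

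Now $Z$ is a proper rigid-analytic variety over $C'$. The primitive comparison theorem \cite[Theorem 3.17]{Sch13}, which does not require smoothness, says that $R\Gamma(Z,\cO_{C'}/p)\to R\Gamma(Z,\cO^+/p)$ is an almost isomorphism. It becomes an isomorphism after tensoring with the maximal ideal $\mathfrak{m}$ of $\cO_{C'}$. The two sheaves in \eqref{eq.prim} are filtered unions of iterated extensions of $\mathfrak{m}\otimes\cO_{C'}/p$ and $\mathfrak{m}\otimes\cO^+/p$, respectively. This proves the claim.
\end{proof}

\subsection{Twisting along the spectral cover}
We first record a functional calculus. At a geometric point, $V_z$ denotes the joint generalized eigenspace with eigenvalue $z$.

\begin{lemma}\label{lem.calculus}
Let $\theta=(\theta_1,\dots,\theta_m)$ be commuting endomorphisms of a vector bundle $V$ on an affinoid perfectoid $U$. Let $Z\subset\mathbb{A}^m_U$ be the $v$-sheaf of joint eigenvalues.
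\begin{enumerate}
\item $Z$ is a spatial diamond, and every $\mu_{p^\infty}$-torsor on $Z$ is trivial $v$-locally on $U$.
\item Let $a\in\cO(U)^m$ and $u\in\Gh(Z)$ satisfy $\log u(z)=a\cdot z$. There is a unique automorphism of $V$ which, at every geometric point, acts on $V_z$ by $u(z)\exp(a\cdot(\theta-z))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A vector $z$ is a joint eigenvalue if and only if the polynomial $b\mapsto\det(b\cdot(z-\theta))$ vanishes. So $Z$ is Zariski closed in a large relative polydisc, and hence spatial. We may assume that $U$ is strictly totally disconnected. Over a connected component of $U$, the sheaf $Z$ is a finite disjoint union of copies of that component, so the torsor is trivial there. By \cite[Proposition 14.9]{Sch17}, it is trivial over a neighbourhood of the component.

(2) Uniqueness is clear, so we may work $v$-locally. The $\theta$-stable full flags form a $v$-cover of $U$. We may therefore assume that $\theta$ is triangular, with diagonal entries $z_1,\dots,z_n:U\to Z$.

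Fix $x\in U$ and divide the indices into classes according to the value $z_k(x)$. Choose $b\in\ZZ^m$ separating these values. After shrinking $U$ around $x$, the function $b\cdot(z_k-z_l)$ is a unit for $k,l$ in different classes. For $k,l$ in the same class, we may assume that $a\cdot(z_k-z_l)$ and $u(z_k)/u(z_l)-1$ lie in $p^2\cO^+$. Then
\begin{equation}\label{eq.close}
u(z_k)=u(z_l)\exp(a\cdot(z_k-z_l)).
\end{equation}
The characteristic polynomial of $b\cdot\theta$ splits into comaximal factors, one for each class $G$. This gives a $\theta$-stable decomposition $V=\bigoplus V_G$. Choose $l\in G$ and put $B=a\cdot(\theta-z_l)$ on $V_G$. By Cayley--Hamilton, $B/p^2$ is integral over $\cO^+$, so $\exp(B)$ converges. By \eqref{eq.close}, the automorphism $u(z_l)\exp(B)$ of $V_G$ has the required values.
\end{proof}

\begin{construction}
Let $W$ be framed and let $(V,\theta)\in\Mod(\cT)$. The \emph{spectral cover} $Z\to W$ is the $v$-sheaf of linear forms $\cT\to\cO$ that are joint eigenvalues of $\theta$ at every geometric point.

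We check that $Z$ is a proper family. Let $\cF$ be as in (F1). A joint eigenvalue $\cF\to\cO$ kills the kernel of $\cF\to\cT$, as one sees at geometric points. So $Z$ is the closed locus in the total space of $\cF^\vee$ on which the polynomial $\tau\mapsto\det(z(\tau)-\theta(\tau))$ vanishes. By Lemma \ref{lem.calculus}, it is quasi-compact and quasi-separated over $W$. On a seminormal geometric fibre $W_t$, these equations are analytic, and they include a monic equation for each coordinate of $z$. Hence $Z_t$ is finite over $W_t$.

Let $\lambda:\cT|_Z\to\cO$ be the tautological form, and put $\cN=\Exp(\lambda_*(\cL|_Z))$. Define sheaves on $W_v$ by
\begin{align*}
\widetilde\cT(U)&=\{(\tau,u)\in\cT(U)\times\Gh(Z_U):\log u=\lambda(\tau)\},\\
\widetilde\cL(U)&=\{(\ell,\nu)\in\cL(U)\times\cN(Z_U):\log\nu=\lambda(\ell)\}.
\end{align*}
For fixed $\ell$, the possible $\nu$ are the sections of a $\mu_{p^\infty}$-torsor on $Z_U$. So $\widetilde\cL$ is a $\widetilde\cT$-torsor by Lemma \ref{lem.calculus}(1). By Lemma \ref{lem.calculus}(2), the group $\widetilde\cT$ acts on $(V,\theta)$. We put
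\[
\Phi(V,\theta)=\widetilde\cL\times^{\widetilde\cT}(V,\theta).
\]
At a geometric point, the generalized $z$-eigenspace of $\Phi(V,\theta)$ consists of symbols $[\ell,\nu,v]$, with $\nu\in\cN_z$ above $z(\ell)$ and $v\in V_z$. They are subject to the relations
\begin{equation}\label{eq.symbols}
[\ell+\tau,u\nu,v]=[\ell,\nu,u\exp(\theta(\tau)-z(\tau))v]\qquad\text{for }\log u=z(\tau).
\end{equation}
\end{construction}

\begin{proposition}\label{prop.twist}
The functor $\Phi$ is an exact $R$-linear symmetric monoidal autoequivalence of $\Mod(\cT)$, with exact inverse. It commutes with pullback along morphisms of framed families, compatibly with composition.
\end{proposition}

\begin{proof}
By Proposition \ref{prop.exp}, we may compute $\Phi(V,\theta)$ with any spectral cover containing $Z$. Given finitely many objects, we use the spectral cover of their direct sum. All morphisms between them are then $\widetilde\cT$-equivariant, so $\Phi$ is a linear functor. On such a finite diagram it is $v$-locally the identity. It is therefore exact and preserves spectral covers. As $\widetilde\cT$ is commutative, twisting by the inverse of $\widetilde\cL$ is an inverse functor.

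Let $(d,\delta):W'\to W$ be a morphism, and let $Z'$ be the spectral cover of $(d^*V,\theta\circ\delta)$. There is a map of proper families $Z\times_WW'\to Z'$ given by $z\mapsto z\circ\delta$. On its source, $\delta$ identifies the pullbacks of $\lambda'_*\cL'$ and $\lambda_*\cL$, and hence those of $\cN'$ and $\cN$. We obtain maps $\widetilde\cT'\to d^*\widetilde\cT$ and $\widetilde\cL'\to d^*\widetilde\cL$ compatible with the actions on $d^*V$. They induce an isomorphism $\Phi d^*\simeq d^*\Phi$, which is given by
\[
[\ell',\nu,v]\mapsto[\delta\ell',\nu,v]\qquad(v\in V_z).
\]

Next, let $Z,Z',Z''$ be the spectral covers of $V$, $V'$ and $V\otimes V'$. Addition gives a map $Z\times_WZ'\to Z''$. Since $\Exp$ is monoidal, the pullback of $\cN''$ is the product of the pullbacks of $\cN$ and $\cN'$. At geometric points, define
\[
[\ell,\nu,v]\otimes[\ell,\nu',v']\mapsto[\ell,\nu\nu',v\otimes v'].
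\]
This respects \eqref{eq.symbols}. To see that it comes from an isomorphism of $v$-bundles, choose local sections $\nu,\nu',\nu''$ above a common $\ell$. Then $\nu\nu'=\zeta\nu''$ for a section $\zeta$ of $\mu_{p^\infty}$ on $Z\times_WZ'$. In these trivializations, our map acts on $V_z\otimes V'_{z'}$ by $\zeta(z,z')$. Such an automorphism exists by Lemma \ref{lem.calculus}(2), applied to the tuple $(\theta\otimes1,1\otimes\theta')$ with $a=0$.

For $\theta=0$ the torsor $\cN$ is canonically trivial, which gives the unit constraint. All coherence identities can be checked at geometric points, where they follow from the two displayed formulas and Proposition \ref{prop.exp}.
\end{proof}

Let $Y$ be a stratum. For a local vector field $\partial$ on $Y$, the endomorphism $\theta(\partial)$ commutes with $\eta_V$ by functoriality. So $\eta_V|_Y$ commutes with $\widetilde\cT$ and induces a field on $\Phi(V,\theta)|_Y$, which we again denote by $\eta_V$.

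\begin{proposition}\label{prop.shift}
On every stratum, the Sen operator of $\Phi(V,\theta)$ is $\eta_V+\theta$.
\end{proposition}

\begin{proof}
It suffices to work near a classical point $y$, with the Kummer torsor of (F3). By Theorem \ref{thm.sen}(3), we may write $V=V(A)$, and $\theta(\partial_i)$ is a matrix $B_i$ commuting with all $A_j$. Choose $m$ such that all $p^mA_i$ and $p^mB_i$ have entries in $p^2\cO^+$ near $y$. Then
\[
p^m\Gamma\to\widetilde\cT,\qquad\gamma\mapsto(\partial_\gamma,\exp\lambda(\partial_\gamma))
\]
is a homomorphism, through which $\gamma$ acts on $V$ by $\exp(\sum\gamma_iB_i)$.

Push out $Y_\infty^{(m)}$ along $\gamma\mapsto\exp\lambda(\partial_\gamma)$. By (F3), the result is a $\Gh$-torsor on $Z_Y$ with logarithm $\lambda_*\cL$. So it differs from $\cN$ by a $\mu_{p^\infty}$-torsor. Since $Z_Y$ is finite over $Y$ and $\cO_{Y,y}$ is strictly henselian, this last torsor is trivial after shrinking $Y$. Thus $\widetilde\cL$ is induced from $Y_\infty^{(m)}$, and
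\[
\Phi(V,\theta)\simeq Y_\infty^{(m)}\times^{p^m\Gamma}V(A)\simeq V(A+B).
\]
Now apply Theorem \ref{thm.sen}(3) again.
\end{proof}

\subsection{$p$-adic Simpson correspondence for framed hypercovers}

\begin{theorem}\label{thm.framed}
Let $T=\Spa(R,R^+)$ be strictly totally disconnected, and let $\cX\to T$ be a proper family. An exponential on $T$ and a framed hypercover of $\cX$ determine an exact $R$-linear equivalence of symmetric monoidal categories
\[
\Phi:\Higgs(\cX/T)\xrightarrow{\simeq}\Vect(\cX_v).
\]
It commutes with morphisms of framed hypercovers, and with base changes $T'\to T$ that respect the exponentials.
\end{theorem}

\begin{proof}
By Proposition \ref{prop.twist}, the functors $\Phi$ on the $W_i$ define an autoequivalence of $\Mod(\cT_\bullet)$. Write $\Phi(V,\theta)=(V',\theta')$. By Proposition \ref{prop.shift}, we have $\ev(\eta_V)=0$ if and only if $\ev(\eta_{V'})=\theta'$, since both conditions can be checked on the strata of $W_0$. By Corollary \ref{cor.embed}, $\Phi$ restricts to the required equivalence. The compatibilities follow from Propositions \ref{prop.exp} and \ref{prop.twist}.
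\end{proof}

\section{$p$-adic Simpson correspondence for degenerating families}

It remains to construct framed hypercovers.

\subsection{Monomial families}
Let $S$ be an affine $\QQ$-scheme or a rigid-analytic variety over $K$. Let $\Sigma\subset\cO(S)$ be a multiplicative subset containing $0$ and the units. We call its elements \emph{constants}. For $c\in\Sigma$, let $S_c\subset S$ be the closed subspace defined by $c=0$.

\begin{definition}
Let $X\to S_c$ be proper and of finite presentation. A \emph{chart} is an \'etale $U\to X$, affine in the case of schemes, with an \'etale $S_c$-morphism
\[
(x_1,\dots,x_m):U\to\Big\{x\in\mathbb{A}^m_{S_c}:\prod_{i\in I_j}x_i^{n_i}=s_j\text{ for }j=1,\dots,r\Big\}.
\]
Here the $I_j\subset\{1,\dots,m\}$ are disjoint and nonempty, $n_i\ge1$, and $s_j\in\Sigma$. Let $H\subset\mathbb{G}_m^m$ be the subgroup defined by $\prod_{i\in I_j}h_i^{n_i}=1$ for all $j$, and let $\mathfrak{h}\subset\QQ^m$ be its Lie algebra. A function is \emph{monomial} for the chart if it is \'etale locally of the form $s\,u\,x^a$, with $s\in\Sigma$, a unit $u$, and $a\in\mathbb{N}^m$.

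A \emph{monomial structure} on $X$ consists of:
\begin{enumerate}
\item finitely many charts covering $X$, such that on each $U\times_XU'$ the coordinates of $U'$ are monomial for $U$;
\item a vector bundle $F$ acting on $\cO_X$ by $S$-derivations, and on each chart an isomorphism $F\simeq\mathfrak{h}\otimes\cO$ under which $a\in\mathfrak{h}$ acts by $x_i\mapsto a_ix_i$.
\end{enumerate}
A \emph{monomial family} is a finite disjoint union of such $X$, possibly with different $c$. An $S$-morphism of monomial families is \emph{monomial} if it pulls back coordinates to monomial functions. A \emph{monomial hypercover} is a hypercover by monomial families with monomial face maps.
\end{definition}

Allowing $c\ne0$ lets us cover components that lie over closed subsets of the base. We call $S$ a \emph{standard base} if it is equipped with an \'etale map $(q_1,\dots,q_l):S\to\mathbb{A}^l$, and $\Sigma$ consists of $0$ and the unit multiples of monomials in the $q_i$.

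Call a section of $\BB$ \emph{tame} if it is $v$-locally of the form $[h^\flat](1+\xi a)$, with $h^\flat\in\cO^\flat$ and $a\in\cO$.

\begin{lemma}\label{lem.tame}
\begin{enumerate}
\item Zero, units, and products of tame sections are tame. Every section of $\cO$ has a tame lift $v$-locally.
\item Two tame lifts of the same section differ $v$-locally by a factor $1+\xi a$. In particular, the only tame lift of $0$ is $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because every function has a compatible system of $p$-power roots $v$-locally. For (2), let $h_1^\flat,h_2^\flat$ be two such systems for one function on $U$. The closed locus $h_2^\flat=\epsilon^\gamma h_1^\flat$ in $U\times\underline{\ZZ_p}$ surjects onto $U$, so it is a $v$-cover. On it we have $[h_2^\flat]=[h_1^\flat](1+\gamma\xi)$.
\end{proof}

\begin{proposition}\label{prop.frame}
Let $S$ be a standard base over $K$, and let $T\to S$ be affinoid perfectoid. Fix compatible systems $q_i^\flat$ of $p$-power roots of the $q_i$ on $T$. Then for every monomial family $X\to S$, the family $W=X\times_ST$ has a frame, functorially for monomial morphisms and in $(T,q^\flat)$. In particular, monomial hypercovers pull back to framed hypercovers.
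\end{proposition}

\begin{proof}
Let $\sigma:\widetilde T\to S$ be the unique lift with $\sigma^*q_i=[q_i^\flat]$. It pulls back constants to tame sections. Suppose that $X$ lies over $S_c$, and let $w:U\to W$ be affinoid perfectoid. On $U$, the section $\sigma^*c$ is a tame lift of $0$. So $\widetilde U\to S$ factors through $S_c$.

The $S$-morphisms $\widetilde U\to X$ lifting $w$ form a pseudo-torsor under the sheaf of derivations $\mathcal{D}(U)=\Hom(w^*\Omega^1_{X/S},\cO_U)$. Let $\cF$ be the pullback of $F$, and let $\cT$ be the image sheaf of $\cF\to\mathcal{D}$. Then (F1) holds.

Locally $w$ factors through a chart. By \'etaleness, a lift of $w$ is then the same as a tuple of lifts $\tilde x_i\in\BB$ of the $x_i$ such that
\begin{equation}\label{eq.lift}
\prod_{i\in I_j}\tilde x_i^{n_i}=\sigma^*s_j\qquad(j=1,\dots,r).
\end{equation}
Let $\cL$ be the sheaf of lifts for which all $\tilde x_i$ are tame. Such a lift pulls back every monomial function to a tame section, so the condition is independent of the chart.

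\emph{The torsor property.} Locally choose any tame lifts $\tilde x_i$. Both sides of \eqref{eq.lift} are tame lifts of $s_j$, so locally the right side is $1+\xi b_j$ times the left side. Multiplying $\tilde x_i$ by $1+\xi b_j/n_i$ for one $i\in I_j$ solves the equation. Hence $\cL$ is locally nonempty. It is stable under $\cT$, since $a\in\mathfrak{h}\otimes\cO$ acts by $\tilde x_i\mapsto\tilde x_i(1+\xi a_i)$.

Any other section of $\cL$ is locally of the form $\tilde x_i(1+\xi a_i)$, for some $a\in\cO^m$. Equation \eqref{eq.lift} gives
\[
\Big(\sum_{i\in I_j}n_ia_i\Big)\prod_{i\in I_j}x_i^{n_i}=0 .
\]
So the closed loci $\{\sum_{i\in I_j}n_ia_i=0\}$ and $\{x_i=0\}$, for $i\in I_j$, form a $v$-cover. On $\{x_i=0\}$ we can change $a_i$ arbitrarily without changing the lift. As the $I_j$ are disjoint, we can arrange $v$-locally that $a\in\mathfrak{h}\otimes\cO$. Thus $\cL$ is a $\cT$-torsor.

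\emph{The strata.} Stratify each geometric fibre by the rank of $\cF\to\mathcal{D}$, giving each piece its reduced structure. On a geometric fibre of the target of a chart, $H$ has finitely many orbits. They are the nonempty loci where exactly a prescribed set of coordinates vanishes. The tangent space of an orbit is the image of $\mathfrak{h}$. So, in a chart, the rank $e$ locus $Y$ is \'etale over the disjoint union of the orbits of dimension $e$. It follows that $Y$ is smooth and $\cT|_Y=\Theta_Y$.

\emph{Condition} (F2). Locally $\tau$ comes from some $a\in\mathfrak{h}\otimes\cO(U)$. For small $z$, the formula $x_i(w)\exp(a_iz)$ defines a family of discs in the target of the chart, each contained in an $H$-orbit. By \'etaleness and quasi-compactness of $U$, it lifts to the chart after shrinking the radius.

\emph{Condition} (F3). On an orbit, take the nonvanishing $x_i$, and omit one from each $I_j$ for which $s_j\ne0$ on the fibre. The remaining ones are invertible \'etale coordinates $y$. Given $y^\flat$, lift these coordinates to $[y^\flat]$, and lift the vanishing coordinates to $0$. If $s_j\ne0$, then \eqref{eq.lift} determines a unique lift of the omitted coordinate, which is a unit. If $s_j=0$, then both sides of \eqref{eq.lift} vanish by Lemma \ref{lem.tame}(2). This defines a map $Y_\infty\to\cL|_Y$, which is equivariant as in Example \ref{ex.smooth}.

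\emph{Functoriality.} A monomial morphism sends $\cL'$ into $\cL$. Taking differences, we see that its differential sends $\cT'$ into $\cT$. On a stratum, every monomial function is locally either zero or a unit. So each connected component of a stratum maps into a stratum.
\end{proof}

\begin{example}\label{ex.residue}
A monomial family is its own hypercover. By Proposition \ref{prop.forms}, a Higgs field on $E$ is therefore a map $\cF\to\End E$, with commuting values, which kills the kernel of $\cF\to\mathcal{D}$ at every geometric point. For a semistable family, $F$ is the relative logarithmic tangent bundle, and this says that the residues vanish. For instance, in the chart $xy=s$, a Higgs field is $B\,dx/x$ with $B$ vanishing on the locus $x=y=0$.
\end{example}

\subsection{Existence of monomial hypercovers}
Over a curve, resolution of singularities is enough.

\begin{proposition}\label{prop.curve}
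Let $X\to S$ be a proper morphism of rigid-analytic varieties over $K$, where $S$ is a smooth curve. Every point $s\in S$ has an affinoid neighbourhood which is a standard base, and over which $X$ has a monomial hypercover.
\end{proposition}

\begin{proof}
We may assume that $S$ is affinoid and has an \'etale coordinate $q$. If $s$ is a classical point, we arrange that $q$ vanishes exactly at $s$.

Using embedded resolution \cite{Tem}, construct inductively a proper surjection $X_i\to M_i$ onto the matching object, where $X_i$ is smooth over $K$ and carries a strict normal crossings divisor $D_i$. We impose the following condition. Consider the preimage of a component of $D_{i-1}$ under a face map and, if $s$ is classical, the fibre over $s$. On each connected component of $X_i$, each of these closed sets is either the whole component or contained in $D_i$.

Locally choose \'etale coordinates on $X_i$ consisting of equations for components of $D_i$ and of units. By construction, transition maps and face maps are monomial in such coordinates.

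Suppose that $s$ is not classical. On each intersection of components of $D_i$, and on $X_i$ itself, the map to $S$ has finitely many critical values, all classical. Indeed, it is constant on each irreducible component of the critical locus. So near $s$ the pairs $(X_i,D_i)$ have relative normal crossings. They have charts with $c=0$ and $r=0$.

Suppose that $s$ is classical. The components of $X_i$ contained in the fibre have charts with $c=q$ and $r=0$. On the other components, near the fibre, we have $q=u\,x^n$ with $u$ a unit and $n\ne0$. \'Etale locally, $u$ can be absorbed into one coordinate. This gives charts with $c=0$, $r=1$ and $s_1=q$. By properness, finitely many charts cover $X_i$ after shrinking $S$.

In all cases, we take $F$ to be the relative logarithmic tangent bundle.
\end{proof}

Over a base of higher dimension we use the following theorem, which settled a conjecture of Abramovich and Karu \cite{AK}.

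\begin{theorem}[{\cite[\S1.3 and \S4]{ALT}}]\label{thm.alt}
Let $Q\to B$ be a proper dominant morphism of integral schemes of finite type over $\QQ$, with $B$ affine, and let $Z\subsetneq Q$ be closed. There exist a projective alteration $B'\to B$, a projective modification $Q'$ of the closure of the generic fibre in $Q\times_BB'$, and strict normal crossings divisors $D\subset Q'$ and $\Delta\subset B'$, with the following properties. The schemes $Q'$ and $B'$ are regular, $D$ contains the preimages of $Z$ and $\Delta$, and $(Q',D)\to(B',\Delta)$ is semistable.
\end{theorem}

Semistable means log smooth, with the equations $s_j$ of the components of $\Delta$ pulling back locally to products $\prod_{i\in I_j}x_i$ of equations of components of $D$, where the $I_j$ are disjoint. Complete the local equations of $D$ by invertible coordinates. This makes $Q'$ a monomial family over any affine open of $B'$ on which the $s_j$ are defined, with $F$ the relative logarithmic tangent bundle.

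Call a valuation ring \emph{admissible} if it contains $\QQ$ and has algebraically closed fraction field. This property passes to localizations, quotients by primes, and ultraproducts. Over such a ring, we regard every element as a constant.

\begin{lemma}\label{lem.valuation}
Let $\Lambda$ be an admissible valuation ring, and let $Y$ be a proper $\Lambda$-scheme of finite presentation. Let $h_1,\dots,h_k$ be functions on affine \'etale $Y$-schemes. Then there are a monomial family $Y'$ over $\Lambda$ and a surjection $Y'\to Y$ such that the pullbacks of all $h_i$ are monomial.
\end{lemma}

\begin{proof}
Descend the data to a proper scheme $Y_0$ over a finitely generated $\QQ$-subalgebra $A\subset\Lambda$. We prove the statement for $Q_\Lambda$, by noetherian induction on the closed subscheme $Q\subset Y_0$. We may assume that $Q$ is integral and that $Q_\Lambda$ is nonempty.

Let $B\subset\Spec A$ be the image of $Q$, with its reduced structure. Its ideal generates a proper ideal of $\Lambda$, whose radical $\mathfrak{p}$ is prime. Put $\Lambda'=\Lambda/\mathfrak{p}$. Then $Q_\Lambda$ and $Q\times_B\Spec\Lambda'$ have the same points. If $\Spec\Lambda'\to B$ is not dominant, then $Q_\Lambda$ maps into a proper closed subset of $Q$, and the induction hypothesis applies. So suppose that it is dominant.

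Choose a closed $Z\subsetneq Q$ outside which each $h_i$ is locally zero or a unit, and apply Theorem \ref{thm.alt}. After pullback to $Q'$, each $h_i$ is, on every connected component of its domain, either zero or invertible outside $D$. Hence it is monomial.

As $\Lambda'$ is admissible and $B'\to B$ is proper and surjective, the map $\Spec\Lambda'\to B$ lifts to $B'$. Since $\Lambda'$ is local, the lift factors through an affine open on which the $s_j$ are defined. Since $\Lambda'$ is the filtered colimit of the rings $\Lambda/(c)$ for $c\in\mathfrak{p}$, the lift extends to an $A$-morphism $\Spec\Lambda/(c)\to B'$ for some such $c$. The base change of $Q'$ along it is a monomial family mapping to $Q_\Lambda$.

The map $Q'\to Q\times_BB'$ is surjective over a dense open $B^\circ\subset B$. So this family covers all points of $Q_\Lambda$ over $B^\circ$. The remaining points lie over a proper closed subset of $Q$, and they are covered by induction.
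\end{proof}

\begin{proposition}\label{prop.algebraic}
Let $X\to S$ be proper, with $S$ affine of finite type over $\QQ$. There are finitely many affine standard bases $S_\alpha\to S$ such that:
\begin{enumerate}
\item each $X\times_SS_\alpha$ has a monomial hypercover;
\item for every admissible valuation ring $\Lambda$, every map $\Spec\Lambda\to S$ lifts to some $S_\alpha$.
\end{enumerate}
\end{proposition}

By (2), the $S_\alpha$ form an $h$-covering of $S$; see \cite[\S2]{BS}.

\begin{proof}
First fix a map $\Spec\Lambda\to S$. Apply Lemma \ref{lem.valuation} successively to the matching objects $M_0=X_\Lambda$, $M_1$ and $M_2$. At each step, take as functions the pullbacks of the coordinates from the previous degree. This gives a monomial hypercover of $X_\Lambda$.

All of its data and defining properties are of finite presentation. So it descends to a finitely generated $\QQ$-subalgebra $A\subset\Lambda$ containing the image of $\cO(S)$, and only finitely many constants occur in it. Resolve the singularities of $\Spec A$ so that the product of the nonzero constants defines a divisor with strict normal crossings support. By the valuative criterion, $\Spec\Lambda$ lifts to the resolution. A small affine neighbourhood of the image of the closed point is a standard base on which each nonzero constant is a unit times a monomial. Thus $\Spec\Lambda\to S$ lifts to a standard base satisfying (1).

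Up to isomorphism there are only countably many such bases over $S$, say $S_1,S_2,\dots$. Suppose that (2) fails for every finite subfamily. For each $n$, choose an admissible $\Lambda_n$ and a map $\Spec\Lambda_n\to S$ that lifts to none of $S_1,\dots,S_n$. A nonprincipal ultraproduct of the $\Lambda_n$ is admissible, so it lifts to some $S_k$. Since $S_k\to S$ is of finite presentation, infinitely many $\Lambda_n$ lift to $S_k$. This is a contradiction.
\end{proof}

The analytification over $\QQ_p$ of a standard base over $\QQ$ is a standard base over $\QQ_p$, and monomial hypercovers analytify to monomial hypercovers. So Proposition \ref{prop.frame} applies to the output of Proposition \ref{prop.algebraic}.

\subsection{Proofs of the main theorems}

\begin{theorem}\label{thm.main}
Let $T=\Spa(R,R^+)$ be strictly totally disconnected and equipped with an exponential. Let $\cX\to T$ be of one of the three types in Theorem \ref{intro.main}. In case (1), assume that $T$ is a product of points. Then $\cX$ has a framed hypercover, and each such hypercover determines an exact $R$-linear equivalence of symmetric monoidal categories
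\[
\Vect(\cX_v)\simeq\Higgs(\cX/T).
\]
\end{theorem}

By Example \ref{ex.exp}, this contains Theorem \ref{intro.main}.

\begin{proof}
By Theorem \ref{thm.framed}, it suffices to construct the hypercover. We may do so separately on the members of a finite clopen partition of $T$. Case (3) follows from Proposition \ref{prop.guo} and Example \ref{ex.smooth}.

For the other cases, we first note that every $q\in R$ has a compatible system of $p$-power roots. The function $|q|$ is continuous on $\pi_0T$. So its nonvanishing locus is a countable disjoint union of clopen sets, and for each $\varepsilon>0$ only finitely many of them meet $\{|q|\ge\varepsilon\}$. On each of these sets $q$ is a unit, so it has such a system of roots, because \'etale covers split. Extend the roots by zero and sum them. The sums converge and give the required system.

In case (2), every open cover of $T$ is refined by a finite clopen partition. So we conclude by Propositions \ref{prop.curve} and \ref{prop.frame}.

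In case (1), descend the scheme to a proper $X\to S$, with $S$ affine of finite type over $\QQ$. Let $S_\alpha$ be as in Proposition \ref{prop.algebraic}. A point of $\pi_0T$ is an ultrafilter $\mathfrak{u}$ on $I$. The colimit of the rings $eR$ over its clopen neighbourhoods is the localized ultraproduct $(\prod_{\mathfrak{u}}C_i^+)[1/p]$, which is an admissible valuation ring. Its spectrum lifts to some $S_\alpha$. By finite presentation, so does $\Spec eR$ for some neighbourhood $e$. Since $\pi_0T$ is compact, there is a finite clopen partition of $T$ whose members each map to the analytification of some $S_\alpha$. Now apply Proposition \ref{prop.frame}.
\end{proof}

Finally we turn to moduli spaces. Let $P$ be a profinite set with a continuous map to $S(C)$. A $v$-bundle on $X\times_S\underline P$ defines a map $P\to M_v(X/S)$. By Corollary \ref{cor.eh}, a Higgs bundle on this family defines a map $P\to M_{\Higgs}(X/S)$. We give each set the finest topology for which all such maps are continuous.

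\begin{theorem}\label{thm.homeo}
Fix an exponential on $C$.
\begin{enumerate}
\item Let $X\to S$ be a proper morphism over $K$, where $S$ is a smooth affinoid curve. There are equivalences $\Vect(X_{s,\proet})\simeq\Higgs(X_{s,\eh})$, for $s\in S(C)$, which together define a homeomorphism $M_v(X/S)\simeq M_{\Higgs}(X/S)$.
\item Let $X\to S$ be a proper morphism of $C$-schemes of finite type, with $S$ affine. The same conclusion holds after base change along some $h$-covering of $S$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case (1), cover $S$ by finitely many affinoids as in Proposition \ref{prop.curve}. Their sets of $C$-points are clopen in $S(C)$. In case (2), descend the morphism to a base of finite type over $\QQ$, and pull back the covering of Proposition \ref{prop.algebraic}. In both cases we obtain a finite clopen partition of $S(C)$, on each member of which the family is pulled back from one with a monomial hypercover over a standard base.

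The map $x\mapsto x^p$ has a continuous section on each coset of $1+p^3\cO_C$ in $C^\times$. Together with $0\mapsto0$, these give a continuous section on $C$. Iterating it gives a continuous section of the projection $C^\flat=\varprojlim C\to C$.

For each continuous $P\to S(C)$, this section provides roots $q_i^\flat$ on $\underline P$, naturally in $P$. The exponential on $\underline P$ is natural in $P$ as well. By Proposition \ref{prop.frame} and Theorem \ref{thm.framed}, we obtain equivalences on the families $X\times_S\underline P$ that commute with restriction to the points of $P$. Taking $P$ to be a point gives a bijection between the two moduli spaces. For general $P$, this bijection matches the maps that define the two topologies. It is therefore a homeomorphism.
\end{proof}

\begin{thebibliography}{AHLB23}

\bibitem[AGT16]{AGT} A.~Abbes, M.~Gros and T.~Tsuji, \emph{The $p$-adic Simpson correspondence}, Ann. of Math. Stud. 193, Princeton University Press, 2016.

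\bibitem[AK00]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic $0$}, Invent. Math. 139 (2000).

\bibitem[ATW20]{ATW} D.~Abramovich, M.~Temkin and J.~W{\l}odarczyk, \emph{Relative desingularization and principalization of ideals}, arXiv:2003.03659.

\bibitem[ALT18]{ALT} K.~Adiprasito, G.~Liu and M.~Temkin, \emph{Semistable reduction in characteristic $0$}, arXiv:1810.03131.

\bibitem[AHLB23]{AHLB} J.~Ansch\"utz, B.~Heuer and A.-C.~Le Bras, \emph{The small $p$-adic Simpson correspondence in terms of moduli spaces}, arXiv:2312.07554.

\bibitem[Bha26]{Bha} B.~Bhatt, \emph{Non-abelian $p$-adic Hodge theory and stacks}, arXiv:2611.13877.

\bibitem[BH22]{BH} B.~Bhatt and D.~Hansen, \emph{The six functors for Zariski-constructible sheaves in rigid geometry}, Compos. Math. 158 (2022).

\bibitem[BS17]{BS} B.~Bhatt and P.~Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

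\bibitem[CL25]{CL} H.~Cai and Z.~Liu, \emph{A $p$-adic Simpson correspondence for singular rigid-analytic varieties}, arXiv:2512.21418.

\bibitem[Fal05]{Fal} G.~Faltings, \emph{A $p$-adic Simpson correspondence}, Adv. Math. 198 (2005).

\bibitem[Gle20]{Gle} I.~Gleason, \emph{Specialization maps for Scholze's category of diamonds}, arXiv:2012.05483.

\bibitem[Guo23]{Guo} H.~Guo, \emph{Hodge--Tate decomposition for non-smooth spaces}, J. Eur. Math. Soc. 25 (2023).

\bibitem[Heu22]{Heu22} B.~Heuer, \emph{Moduli spaces in $p$-adic non-abelian Hodge theory}, arXiv:2207.13819.

\bibitem[Heu25]{Heu25} B.~Heuer, \emph{A $p$-adic Simpson correspondence for smooth proper rigid varieties}, Invent. Math. 240 (2025).

\bibitem[HX24]{HX} B.~Heuer and D.~Xu, \emph{$p$-adic non-abelian Hodge theory for curves via moduli stacks}, arXiv:2402.01365.

\bibitem[KL16]{KL} K.~S.~Kedlaya and R.~Liu, \emph{Relative $p$-adic Hodge theory, II: Imperfect period rings}, arXiv:1602.06899.

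\bibitem[RC22]{RC} J.~E.~Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.

\bibitem[Sch13]{Sch13} P.~Scholze, \emph{Perfectoid spaces: a survey}, Current Developments in Mathematics 2012, International Press, 2013.

\bibitem[Sch17]{Sch17} P.~Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW20]{SW} P.~Scholze and J.~Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton University Press, 2020.

\bibitem[Tem18]{Tem} M.~Temkin, \emph{Functorial desingularization over $\mathbf{Q}$: boundaries and the embedded case}, Israel J. Math. 224 (2018).

\end{thebibliography}

\end{document}
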